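\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Meyer's theorem in all locally compact groups]{Product sets of sparse sets and Meyer's theorem in all locally compact groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Meyer's theorem for strong approximate lattices in an arbitrary locally compact second countable group: if the hull of a uniformly discrete approximate subgroup $\Lambda$ carries a non-trivial invariant probability measure, then $\Lambda^4$ contains a model set, and finitely many translates of this model set cover $\Lambda$. Earlier results required the ambient group to be amenable or linear. We derive this from an inverse theorem of Balog--Szemer\'edi--Gowers--Freiman type: an ergodic random discrete set has positive multiplicative energy if and only if a positive proportion of it lies in finitely many translates of a model set. We also show that a countable approximate group has a locally compact model if and only if it is commensurable with a non-paradoxical set.
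\end{abstract}

\maketitle

\section{Introduction}

\subsection{General comments}
Two principles govern much of the theory of product sets. The first, due to Bogolyubov and F\o lner, says that products of large sets \emph{contain} structured sets. The second, due to Freiman for finite sets and to Meyer for infinite discrete sets, says that a set with a small product set is \emph{contained} in a structured set.

Both principles originate in abelian groups. Bj\"orklund and Fish \cite{BF} showed that the first one survives in every countable group if one of the factors is \emph{strongly non-paradoxical}, that is, has positive mass for an invariant mean on the algebra generated by its own translates. Here we show that a hypothesis of this kind gives both principles, for sparse sets, in every locally compact second countable (lcsc) group.

\subsection{Structured sets in locally compact groups}
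Let $G$ be an lcsc group. A \emph{cut-and-project scheme} consists of a countable subgroup $\Gamma<G$, an lcsc group $H$, and a homomorphism $\tau:\Gamma\to H$ with dense image whose graph is a lattice in $G\times H$. Its \emph{model sets} are the sets $\tau^{-1}(W)$, where $W$ is a relatively compact identity neighborhood in $H$. These are the sparse analogues of Bohr sets.

Two sets are \emph{commensurable} if each is covered by finitely many left translates of the other. Since $\tau(\Gamma)$ is dense, all model sets of a given scheme are commensurable. A set $D\subset G$ is \emph{uniformly locally finite} if $\sup_{h\in G}|D\cap Vh|<\infty$ for every compact $V\subset G$. Model sets have this property, because the graph of $\tau$ has finite intersection with $VV^{-1}\times WW^{-1}$.

\subsection{Large sets in locally compact groups}
An \emph{approximate subgroup} is a symmetric set $\Lambda\ni e$ which is commensurable with $\Lambda^2$. It is \emph{uniformly discrete} if $e$ is isolated in $\Lambda^2$; all powers of $\Lambda$ are then uniformly locally finite. The \emph{hull} of $\Lambda$ is the closure of its right translates in the Chabauty--Fell space of closed subsets of $G$. Following Bj\"orklund and Hartnick \cite{BH}, a \emph{strong approximate lattice} is a uniformly discrete approximate subgroup whose hull carries an invariant probability measure which does not charge the empty set.

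We also consider random discrete sets with no algebraic structure assumed. Let $G$ be unimodular with Haar measure $m$, and let it act in a Borel manner on a standard Borel space $X$ with an ergodic invariant probability measure $\mu$. For $A\subset X$ and $x\in X$, put
\[
A_x:=\{g\in G : gx\in A\}.
\]
We call a Borel set $Z\subset X$ a \emph{cross section} if $Z_x$ is almost surely non-empty and $\sup_x|Z_x\cap V|<\infty$ for every compact $V$. The \emph{intensity} $\nu(A)$ of a Borel set $A\subset Z$ is defined by
\[
\int_X|A_x\cap V|\,d\mu(x)=\nu(A)\,m(V).
\]
The \emph{return set}
\[
R_Z:=\{g\in G:\nu(Z\cap gZ)>0\}
\]
is countable and symmetric, and it is contained in $Z_xZ_x^{-1}$ for almost every $x$ (see Subsection \ref{ss:transverse}).

Let $\cP$ be the set of continuous compactly supported probability densities on $G$. For $f\in\cP$, let $w_f(g):=\int f(gh)f(h)\,dm(h)$. We define the \emph{energy} of $Z$ by
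\[
\cE(Z):=\inf_{f\in\cP}\ \sum_{g\in G}\nu(Z\cap gZ)^2\,w_f(g).
\]
If $X=G$ is finite and $m(G)=1$, this is the usual multiplicative energy $\sum_g|Z\cap gZ|^2$. If $G$ is non-compact and $R_Z=\{e\}$, the energy is zero.

\subsection{Pit-falls for non-amenable groups}
Meyer \cite{Me} proved that a relatively dense, uniformly discrete approximate subgroup of an abelian group is commensurable with a model set. For general groups this is false, as Hrushovski \cite{Hr2} showed by means of a quasimorphism. Hence the invariant measure cannot be omitted from Theorem \ref{thm:meyer} below.

On the other hand, an invariant measure on the hull gives much less than amenability does. It measures Boolean combinations of translates from one side, but it does not measure product sets, and there is no commuting action from the other side. The stabilizer arguments of \cite{Hr1,MW} therefore do not apply directly.

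\subsection{Statements of main results}

\begin{theorem}\label{thm:meyer}
Let $G$ be an lcsc group and let $\Lambda\subset G$ be a strong approximate lattice. Then there are a model set $\Sigma$ and a finite set $F\subset G$ such that
\[
\Sigma\subset\Lambda^4\qquad\text{and}\qquad\Lambda\subset F\Sigma.
\]
\end{theorem}

Model sets with sufficiently regular symmetric windows are strong approximate lattices \cite{BH,BHP}, so the theorem classifies strong approximate lattices up to commensurability. In particular, a group which contains one is a direct factor of a group which contains a lattice.

Behind Theorem \ref{thm:meyer} lies the following inverse theorem, which makes no reference to approximate subgroups.

\begin{theorem}\label{thm:inverse}
Let $G$ be a unimodular lcsc group and let $Z$ be a cross section.
\begin{enumerate}
\item[(a)] We have $\cE(Z)>0$ if and only if there are a Borel set $A\subset Z$ with $\nu(A)>0$, a model set $\Sigma$ and an integer $N$ such that almost every $A_x$ is covered by $N$ right translates of $\Sigma$. In this case $R_Z^2$ contains a model set.
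\item[(b)] Suppose that $Z_xZ_x^{-1}$ is almost surely uniformly locally finite. Then there are a model set $\Sigma\subset R_Z^2$ and a finite set $F\subset G$ such that almost every $Z_x$ is contained in a right translate of $F\Sigma$.
\end{enumerate}
\end{theorem}

Our last result needs no ambient topology. A \emph{locally compact model} of an approximate subgroup $\Lambda$ is a homomorphism $\tau$ from $\langle\Lambda\rangle$ to a locally compact group such that $\tau(\Lambda)$ is relatively compact and $\tau^{-1}(U)\subset\Lambda^n$ for some identity neighborhood $U$ and some $n$. We call a subset $B$ of a group \emph{non-paradoxical} if the ring of sets generated by its left translates carries a left invariant, finitely additive measure which gives $B$ finite positive mass. This is the notion of \cite{BF}, except that the whole group may now have infinite mass.

\begin{theorem}\label{thm:model}
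A countable approximate subgroup $\Lambda$ has a locally compact model if and only if it is commensurable with a non-paradoxical subset of $\langle\Lambda\rangle$.
\end{theorem}

\subsection{Connection to earlier results}
The problem of extending Meyer's theorem to non-abelian groups was raised in \cite{BH}. Machado solved it for amenable groups \cite{Ma1} and for strong approximate lattices in higher rank semisimple groups \cite{Ma2}. Hrushovski \cite{Hr2} treated semisimple groups over local fields, and Machado \cite{Ma3} described approximate lattices in linear algebraic groups over local fields. These works use either amenability or the structure of algebraic groups. To our knowledge, Theorem \ref{thm:meyer} is the first result without a restriction on $G$. It says nothing about approximate lattices which are not strong, and these are covered by \cite{Hr2,Ma3} in the groups considered there.

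For $G=\mathbb{R}^d$, Theorem \ref{thm:inverse}(b) is close to the theorem of Lagarias \cite{La}, and Baake and Moody \cite{BM} construct cut-and-project schemes from autocorrelations in abelian groups. The counterpart of Theorem \ref{thm:inverse} for finite sets is the combination of \cite{Ta} and \cite{BGT}. Unlike those results, ours are purely qualitative.

The space $\Omega$ of Section \ref{sec:prelim} is a version of the intersection space of Bj\"orklund, Hartnick and Karasik \cite{BHK}. Avraham-Re'em, Bj\"orklund and Cullman \cite{ABC} showed that the volume of that space is minimal exactly for systems induced from lattices. We show that any invariant subset of finite positive volume already forces a cut-and-project scheme. The passage from an invariant kernel to an isometric factor is classical for probability measures. It underlies the use of compact operators and of the Kronecker--Mackey factor in \cite[Section 6]{BF}, which was our starting point.

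Locally compact models were constructed by Hrushovski \cite{Hr1} and by Massicot and Wagner \cite{MW} from an invariant measure on \emph{all} definable sets, and they need not exist in general \cite{HKP}. Theorem \ref{thm:model} weakens this hypothesis to one which is also necessary. Its proof adapts the minimal idempotents of de Leeuw and Glicksberg \cite{dLG}. For a related approach to F\o lner's theorem in amenable groups, see Conant \cite{Co}.

\subsection{An outline of Theorems \ref{thm:meyer} and \ref{thm:inverse}}
Let $Z$ be a cross section. Fix a countable subgroup $\Delta<G$ containing $R_Z$, and put $Y:=\Delta Z$. The intensity extends to a $\sigma$-finite $\Delta$-invariant measure $\nu$ on $Y$. If $Y'\subset Y$ is a $\Delta$-invariant Borel set, then $Y'_x$ is a union of cosets $\Delta t$. By ergodicity their number is almost surely constant, and we denote it by $c(Y')\in\{0,1,\dots,\infty\}$.

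\subsubsection{From small difference sets to energy}

\begin{proposition}\label{prop:energy}
Let $A\subset Z$ be a Borel set with $\nu(A)>0$, and let $D\subset G$ be uniformly locally finite. If almost every $A_x$ is a union of $N$ sets $P$ with $PP^{-1}\subset D$, then $\cE(Z)>0$.
\end{proposition}

\subsubsection{Producing an isometric factor}
The next step is the central one. We write $B(o,r)$ for an open ball.

\begin{proposition}\label{prop:factor}
Suppose $\cE(Z)>0$. Then there are a $\Delta$-invariant Borel set $Y_1\subset Y$ with $0<c(Y_1)<\infty$, a separable metric space $(M,d)$ on which $\Delta$ acts isometrically with dense orbits, an equivariant Borel map $p:Y_1\to M$, a point $o\in M$ and $r>0$ such that:
\begin{enumerate}
\item[(i)] closed balls of radius $2r$ are compact and have uniformly bounded $p_*\nu$-measure;
\item[(ii)] $\nu\big(Z\cap p^{-1}B(o,\eps)\big)>0$ for every $\eps>0$;
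\item[(iii)] for some $\eps>0$, every $\gamma\in\Delta$ which moves each point of $B(o,r)$ by at most $\eps$ belongs to $R_Z^2$.
\end{enumerate}
\end{proposition}

\subsubsection{Producing a lattice}
The next two statements refer to these data.

\begin{proposition}\label{prop:lattice}
There is a cut-and-project scheme with model sets $\Sigma_0$ and $\Sigma_1$ such that $\Sigma_0\subset R_Z^2$ and
\[
\{\delta\in\Delta:\delta B(o,r)\cap B(o,r)\neq\emptyset\}\subset\Sigma_1.
\]
\end{proposition}

\subsubsection{Getting a compact window}

\begin{proposition}\label{prop:window}
Suppose that $Z_xZ_x^{-1}\subset D$ almost surely, where $D\subset\Delta$ is uniformly locally finite. Then $Z\subset F\,p^{-1}B(o,r)$ modulo a $\nu$-null set, for some finite set $F\subset\Delta$.
\end{proposition}

\subsubsection{Proof of Theorem \ref{thm:inverse}}
The ``if'' part of (a) is Proposition \ref{prop:energy} with $D=\Sigma\Sigma^{-1}$, which is contained in a model set.

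Suppose $\cE(Z)>0$, and apply Propositions \ref{prop:factor} and \ref{prop:lattice}. Put $B:=p^{-1}B(o,r)$ and $A:=Z\cap B$, so that $\nu(A)>0$. If $\delta\in\Delta$ and both $tx$ and $\delta tx$ lie in $B$, then $\delta\in\Sigma_1$. Hence
\begin{equation}\label{eq:coset}
B_x\cap\Delta t\subset\Sigma_1t\qquad\text{for all }t\in B_x.
\end{equation}
Almost every $B_x$ meets at most $c(Y_1)$ cosets of $\Delta$, so $A_x$ is covered by $c(Y_1)$ right translates of $\Sigma_1$. As $\Sigma_0\subset R_Z^2$, this proves (a).

In (b), the closed set $Z_xZ_x^{-1}$ depends only on the orbit of $x$, so it is almost surely equal to a fixed countable set $D$. By Proposition \ref{prop:energy} the energy is positive. Choose $\Delta$ to contain $D$. Then $c(Y)=1$, and Proposition \ref{prop:window} and \eqref{eq:coset} give $Z_x\subset FB_x\subset F\Sigma_1t$ for almost every $x$ and any $t\in B_x$. Finally, $\Sigma_1$ is covered by finitely many left translates of $\Sigma_0$. \qed

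\subsubsection{Proof of Theorem \ref{thm:meyer}}
Let $X$ be the hull of $\Lambda$, with the action $g\cdot P=Pg^{-1}$. By ergodic decomposition it carries an ergodic invariant probability measure $\mu$ with $\mu(\{\emptyset\})=0$. Since $\Lambda^2$ is closed, $PP^{-1}\subset\Lambda^2$ for every $P\in X$.

We first check that $G$ is unimodular. Let $m_r$ be a right Haar measure, and write $m_r(gV)=\chi(g)m_r(V)$. By invariance, $\int|P\cap V|\,d\mu=\iota\,m_r(V)$ for some $0<\iota<\infty$. If $\lambda\in\Lambda^2$, then $\lambda^{-1}P$ lies in a right translate of $\Lambda^4$. Thus, for a compact identity neighborhood $V$,
\[
\iota\,\chi(\lambda)\,m_r(V)=\int|\lambda^{-1}P\cap V|\,d\mu(P)\le\sup_h|\Lambda^4\cap Vh|.
\]
So $\chi$ is bounded on $\Lambda^2$, and $P\mapsto\sup_{a\in P}\log\chi(a)$ is a real random variable. Its law is invariant under translation by $\log\chi(G)$, which forces $\chi=1$.

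The set $Z:=\{P\in X:e\in P\}$ satisfies $Z_P=P$. It is therefore a cross section with $R_Z\subset\Lambda^2$, and $\cE(Z)>0$ by Proposition \ref{prop:energy}. Take $\Delta=\langle\Lambda\rangle$, and let $A$, $\Sigma_0$ and $\Sigma_1$ be as in the previous proof. Then $\Sigma_0\subset\Lambda^4$ and $R_A\subset\Sigma_1$.

Since $(\Lambda Z)_P=\Lambda P$ lies in a right translate of $\Lambda^3$, we have $\nu(\Lambda A)<\infty$. Let $F\subset\Lambda$ be a maximal set containing $e$ for which the translates $fA$, $f\in F$, are pairwise disjoint modulo null sets. Then $F$ is finite, and maximality gives
\begin{equation}\label{eq:packing}
\Lambda\subset FR_A.
\end{equation}
As $\Sigma_1$ is commensurable with $\Sigma_0$, the theorem follows. \qed

\subsection{An outline of Theorem \ref{thm:model}}

\subsubsection{F\o lner's theorem in infinite measure}
There is now no ambient probability space to average over, and a different argument is needed. We define $R_Z$ by the same formula as before.

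\begin{proposition}\label{prop:folner}
Let a countable group act on a $\sigma$-finite measure space $(Y,\nu)$, preserving $\nu$. Suppose that $Z\subset Y$ satisfies $\nu(Z)>0$ and $\nu(R_ZZ)<\infty$. Then there are a locally compact group $H$, a homomorphism $\tau:\langle R_Z\rangle\to H$ with dense image, and a relatively compact open identity neighborhood $U\subset H$ such that
\[
R_Z\subset\tau^{-1}(U)\subset R_Z^2.
\]
Moreover, $R_Z$ contains a right translate of every finite subset of $\tau^{-1}(U)$.
\end{proposition}

\subsubsection{Proof of Theorem \ref{thm:model}}
Let $B\subset\langle\Lambda\rangle$ be non-paradoxical and commensurable with $\Lambda$. Then $B\subset\Lambda^j$ for some $j$. Let $Y$ be the Stone space of the countable ring generated by the left translates of $B$. The given measure extends to an invariant $\sigma$-finite Radon measure $\nu$ on $Y$. Let $Z$ be the compact open set corresponding to $B$, so that $R_Z\subset BB^{-1}$.

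Each $\Lambda^nB$ is covered by finitely many left translates of $B$, so $\nu(\Lambda^nZ)<\infty$ for all $n$. As in \eqref{eq:packing}, we have $\Lambda\subset FR_Z$ for a finite set $F\subset\Lambda$ containing $e$. The set $Z':=FZ$ has return set $R_{Z'}=FR_ZF^{-1}$, and hence
\[
\Lambda\subset R_{Z'}\subset\Lambda^{2j+2}.
\]
Proposition \ref{prop:folner}, applied to $Z'$, gives a locally compact model of $\Lambda$.

Conversely, let $\tau:\langle\Lambda\rangle\to H$ be a model, with $\tau^{-1}(U)\subset\Lambda^n$. We may assume that $\tau$ has dense image. Choose a compact identity neighborhood $W\subset U$ with null boundary, for instance a generic superlevel set of a bump function. Then $B:=\tau^{-1}(W)$ is commensurable with $\Lambda$. For a relatively compact set $C\subset H$ with null boundary, assign to $\tau^{-1}(C)$ the left Haar measure of $C$. If $\tau^{-1}(C)$ is empty, then $C$ has empty interior and is null. So this is a well-defined invariant, finitely additive measure, and $B$ is non-paradoxical. \qed

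\subsection{Organization of the paper}
Section \ref{sec:prelim} introduces transverse measures and expresses the energy as the squared norm of an invariant kernel. The five propositions above are proved in the five sections which follow it. The last of these is independent of the others.

\section{Preliminaries and basic notions}\label{sec:prelim}

Here and in the next four sections, $G$ is unimodular and $Z$ is a cross section. All Hilbert spaces are real. The measurability of the sums below is guaranteed by the Lusin--Novikov theorem.

\subsection{Transverse measures}\label{ss:transverse}
Let $\Delta<G$ be any countable subgroup, and let $Y=\Delta Z$. For $A\subset X$ and $g,h\in G$, we have $(gA)_{hx}=gA_xh^{-1}$. If $A$ is a Borel subset of a translate of $Z$, then $V\mapsto\int|A_x\cap V|\,d\mu$ is a right invariant Radon measure on $G$, and so equals $\nu(A)m$ for a finite constant $\nu(A)$. By countable additivity we obtain a $\sigma$-finite measure $\nu$ on $Y$. It is $\Delta$-invariant because $m$ is also left invariant. A Borel set $A\subset Y$ is null if and only if $A_x$ is almost surely empty; otherwise, by ergodicity, $A_x$ is almost surely non-empty.

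For every Borel function $\Phi\ge0$ on $G\times Y$ we have Campbell's formula
\begin{equation}\label{eq:campbell}
\int_X\sum_{g\in Y_x}\Phi(g,gx)\,d\mu(x)=\int_{G\times Y}\Phi\,d(m\times\nu),
\end{equation}
since it holds for indicators of rectangles.

As $\Delta$ is arbitrary, invariance shows that $R_Z$ is symmetric. For compact $V$ we have
\[
\sum_{g\in V}\nu(Z\cap g^{-1}Z)\le\int_Z|Z_y\cap V|\,d\nu(y)<\infty,
\]
so $R_Z$ is countable. If $g\in R_Z$, then $Z_x\cap gZ_x$ is almost surely non-empty, that is, $g\in Z_xZ_x^{-1}$. From now on, $\Delta$ contains $R_Z$.

We record a special case of \eqref{eq:campbell}. For Borel sets $A,B\subset Z$, $g\in G$ and $f\in\cP$,
\begin{equation}\label{eq:pairs}
\int_X\ \sum_{a\in A_x,\ b\in B_x,\ ab^{-1}=g}f(a)f(b)\,d\mu(x)=\nu(A\cap gB)\,w_f(g).
\end{equation}

\subsection{Induced spaces}
Let a subgroup $\Gamma<\Delta$ act on a standard $\sigma$-finite measure space $T$, preserving the measure. It acts freely on $G\times T$ by $\gamma(g,t)=(\gamma g,\gamma t)$. If this action has a Borel fundamental domain, we use it to put a measure on
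\[
[T]_\Gamma:=\Gamma\backslash(G\times T).
\]
This measure does not depend on the fundamental domain, and it is invariant under the $G$-action $h\cdot[g,t]=[gh^{-1},t]$. Fundamental domains pull back under equivariant Borel maps $T'\to T$. If such a map preserves the measure, then $[T']_\Gamma$ and $[T]_\Gamma$ have the same total mass.

The map $G\times Y\to X$ given by $(g,y)\mapsto g^{-1}y$ is countable-to-one and constant on $\Gamma$-orbits. By the Lusin--Novikov theorem, $G\times Y$ is a countable union of Borel sets on which this map is injective. Choosing in each orbit the point of the first such set which it meets, we get a Borel fundamental domain. Thus $[T]_\Gamma$ is defined whenever $T$ maps equivariantly to $Y$.

Let $\cF\subset G\times Y$ be a fundamental domain for $\Delta$. If $Y'\subset Y$ is $\Delta$-invariant, then \eqref{eq:campbell}, applied to the indicator of $\cF\cap(G\times Y')$, shows that $[Y']_\Delta$ has mass $c(Y')$.

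\subsection{Invariant kernels}
Let $\Omega:=[Y\times Y]_\Delta$, with fundamental domain $\cF\times Y$. By Fubini's theorem, the $G$-invariant vectors in $L^2(\Omega)$ are the $\Delta$-invariant functions $k$ on $Y\times Y$ for which
\begin{equation}\label{eq:norm}
\|k\|_\Omega^2=\int_{\cF}\|k(y,\cdot)\|^2_{L^2(\nu)}\,dm(g)\,d\nu(y)
\end{equation}
is finite. We call them \emph{invariant kernels}.

A \emph{box} is a set $C=A\times A'$, where $A$ and $A'$ are Borel subsets of $\Delta$-translates of $Z$. For $f\in\cP$, define a function on $\Omega$ by
\[
\Theta_f^C(g,y,y'):=\sum_{\delta\in\Delta}f(\delta g)\,1_C(\delta y,\delta y').
\]
Its integral is $\nu(A)\nu(A')$ and it is bounded by $\sup_x\sum_{a\in A_x}f(a)$, so it belongs to $L^2(\Omega)$. Unfolding the sum gives
\begin{equation}\label{eq:inner}
\big\langle\Theta_f^{A\times A'},\Theta_f^{B\times B'}\big\rangle_\Omega=\sum_{\delta\in\Delta}\nu(A\cap\delta B)\,\nu(A'\cap\delta B')\,w_f(\delta),
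\end{equation}
and also $\langle\Theta_f^C,k\rangle_\Omega=\int_Ck\,d(\nu\times\nu)$ for every invariant kernel $k$. Hence the orthogonal projection $\kappa_C$ of $\Theta_f^C$ to the invariant kernels does not depend on $f$, and
\begin{equation}\label{eq:kappa}
\langle\kappa_C,k\rangle_\Omega=\int_Ck\,d(\nu\times\nu)\qquad\text{for every invariant kernel }k.
\end{equation}

Fix $f_0\in\cP$, and let $\cP_0\subset\cP$ be the convex hull of its right translates. If $D$ is uniformly locally finite, then
\begin{equation}\label{eq:density}
\sum_{g\in D}w_f(g)\le K_D:=\sup_{h\in G}\sum_{g\in D}f_0(gh)<\infty\qquad\text{for all }f\in\cP_0.
\end{equation}

\begin{lemma}\label{lem:mean}
Given finitely many boxes $C$ and finitely many Borel sets $A\subset Z$, there is a sequence $(f_n)$ in $\cP_0$ such that, for all of them,
\[
\Theta_{f_n}^C\to\kappa_C\ \text{ in }L^2(\Omega)\qquad\text{and}\qquad\sum_{a\in A_x}f_n(a)\to\nu(A)\ \text{ in }L^2(\mu).
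\]
In particular $\cE(Z)=\|\kappa_{Z\times Z}\|_\Omega^2$, and the infimum defining $\cE(Z)$ may be taken over $\cP_0$.
\end{lemma}

\begin{proof}
For an orthogonal representation of any group, the closed convex hull of the orbit of a vector contains the projection of that vector to the invariant vectors; it is the element of least norm. We apply this to a finite direct sum of copies of $L^2(\Omega)$ and $L^2(\mu)$, and to the vector with coordinates $\Theta^C_{f_0}$ and $x\mapsto\sum_{a\in A_x}f_0(a)$. Composition with $h\in G$ replaces $f_0$ by $f_0(\cdot\,h^{-1})$ in every coordinate, and $\mu$ is ergodic. This gives the sequence $(f_n)$.

By \eqref{eq:inner}, $\cE(Z)=\inf_{f\in\cP}\|\Theta_f^{Z\times Z}\|_\Omega^2$. Each of these norms is at least the norm of the projection $\kappa_{Z\times Z}$, and the last assertion follows.
\end{proof}

\section{Proof of Proposition \ref{prop:energy}}

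Let $f\in\cP_0$. We may assume that the $N$ sets which make up $A_x$ are disjoint. Summing \eqref{eq:pairs} over $g\in D$, and keeping only the pairs $a,b$ which lie in the same one of these sets, we get
\[
\sum_{g\in D}\nu(A\cap gA)\,w_f(g)\ge\frac1N\int_X\Big(\sum_{a\in A_x}f(a)\Big)^2d\mu(x)\ge\frac{\nu(A)^2}{N}.
\]
The Cauchy--Schwarz inequality and \eqref{eq:density} now give
\[
\sum_{g}\nu(Z\cap gZ)^2\,w_f(g)\ge\frac{\nu(A)^4}{N^2K_D}.
\]
By Lemma \ref{lem:mean}, $\cE(Z)>0$. \qed

\section{Proof of Proposition \ref{prop:factor}}

\subsection{The kernel}
Let $k:=\kappa_{Z\times Z}$. By Lemma \ref{lem:mean} it is non-zero, and it is an almost everywhere limit of functions $\Theta_f^{Z\times Z}$ with $f\in\cP_0$. We can therefore choose a Borel version of $k$ which is non-negative, symmetric and $\Delta$-invariant everywhere. For $f\in\cP_0$,
\[
\int_Y\Theta_f^{Z\times Z}(g,y,y')\,d\nu(y')\le K:=\nu(Z)\sup_x\sum_{a\in Z_x}f_0(a),
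\]
so Fatou's lemma yields
\begin{equation}\label{eq:rows}
\int_Yk(y,y')\,d\nu(y')\le K\qquad\text{for almost every }y.
\end{equation}

The function $y\mapsto\|k(y,\cdot)\|_{L^2(\nu)}$ is $\Delta$-invariant. By \eqref{eq:norm}, there is $t>0$ such that the set $Y'$ on which it takes values in $[t,\infty)$ satisfies $0<c(Y')<\infty$. Since $c$ is additive and takes integer values, an invariant Borel set $Y_1\subset Y'$ with the least positive value of $c$ is ergodic for $\Delta$.

After discarding an invariant null set, we may assume that \eqref{eq:rows} holds for all $y\in Y_1$, and that $\|k(y,\cdot)\|_{L^2(\nu)}$ equals a constant $\rho>0$ on $Y_1$. The map
\[
p:Y_1\to L^2(Y,\nu),\qquad p(y):=k(y,\cdot),
\]
is Borel and $\Delta$-equivariant. Let $M$ be the support of $\bar\nu:=p_*\nu$ in the separable Hilbert space $L^2(Y,\nu)$, with the induced complete metric $d$. Discarding another invariant null set, we may assume that $p(Y_1)$ is a dense subset of $M$.

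Let $\xi,\xi'\in M$ and $\eps>0$. By ergodicity, the set $\Delta B(\xi,\eps)$ is $\bar\nu$-conull, so it meets $B(\xi',\eps)$. As the action is isometric, every orbit is dense. In particular,
\begin{equation}\label{eq:lower}
\inf_{\xi'\in M}\bar\nu\big(B(\xi',\eps)\big)\ge\bar\nu\big(B(\xi,\eps/2)\big)>0.
\end{equation}

\subsection{Local compactness}
For $y\in Y_1$, the symmetry of $k$ and \eqref{eq:rows} give
\[
\int_{Y_1}\langle p(y),p(y')\rangle\,d\nu(y')\le\int_Yk(y,s)\int_Yk(s,y')\,d\nu(y')\,d\nu(s)\le K^2.
\]
The integrand on the left is non-negative, and it is at least $\rho^2/2$ whenever $d(p(y),p(y'))\le\rho$. Hence every ball of radius $\rho/2$ in $M$ has measure at most $2K^2/\rho^2$. Together with \eqref{eq:lower}, this bounds the size of an $\eps$-separated subset of a closed ball of radius $\rho/3$, for every small $\eps$. Such balls are therefore compact, and (i) holds with $r:=\rho/6$.

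Since $Y_1=\Delta(Z\cap Y_1)$, the set $Z\cap Y_1$ is not null. Any point $o$ in the support of $p_*(\nu|_{Z\cap Y_1})$ satisfies (ii).

\subsection{Small displacements are products of two returns}
Let $A:=Z\cap p^{-1}B(o,r)$. For $\gamma\in\Delta$, put
\[
\psi(\gamma):=\langle k,\kappa_{\gamma A\times A}\rangle_\Omega=\int_A\langle\gamma p(y),1_A\rangle\,d\nu(y),
\]
where the second equality comes from \eqref{eq:kappa}.

We claim that $\psi(e)>0$. Let $k'$ be the indicator of the set of pairs $(y,y')\in Y_1\times Y_1$ with $d(p(y),p(y'))<2r$. It is an invariant kernel, by (i), \eqref{eq:norm} and the finiteness of $c(Y_1)$. By \eqref{eq:kappa}, $\langle\kappa_{A\times A},k'\rangle_\Omega=\nu(A)^2>0$, so $\kappa_{A\times A}\neq0$. Lemma \ref{lem:mean} shows that $k\ge\kappa_{A\times A}\ge0$, and the claim follows.

If $\gamma$ moves each point of $B(o,r)$ by at most $\eps$, then $|\psi(\gamma)-\psi(e)|\le\eps\,\nu(A)^{3/2}$. For small enough $\eps$, this gives $\psi(\gamma)>0$. On the other hand, by \eqref{eq:inner} and Lemma \ref{lem:mean},
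\[
\psi(\gamma)=\lim_n\sum_{\delta\in\Delta}\nu(Z\cap\delta\gamma A)\,\nu(Z\cap\delta A)\,w_{f_n}(\delta)
\]
for a suitable sequence $(f_n)$. So there is $\delta$ such that both $\delta\gamma$ and $\delta$ lie in $R_Z$. Thus $\gamma\in R_Z^2$, which is (iii). \qed

\section{Proof of Proposition \ref{prop:lattice}}

\subsection{The internal group}
A \emph{chain} is a finite sequence in $M$ whose consecutive points are at distance less than $r$. Being joined by a chain is an equivalence relation whose classes are open and closed. Since orbits are dense, $\Delta$ permutes the classes transitively. Let $M_0$ be the class of $o$, let $\Gamma<\Delta$ be its stabilizer, and let $Y_0:=p^{-1}(M_0)$. The $\Gamma$-orbits are dense in $M_0$.

For $\xi,\xi'\in M_0$, let $d_0(\xi,\xi')$ be the infimum of the total lengths of the chains joining them. This is a $\Gamma$-invariant metric with $d_0\ge d$, and $d_0=d$ whenever $d<r$.

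The metric $d_0$ is proper. Indeed, by deleting points, a chain of length at most $s$ can be reduced to one in which any two consecutive steps have total length at least $r$. It then has at most $2s/r+1$ steps. The set of points reached from $o$ in $n$ steps is relatively compact, by induction on $n$: if it is covered by finitely many balls of radius $r$, then the next such set is covered by finitely many balls of radius $2r$.

By the Arzel\`a--Ascoli theorem, the isometry group of $(M_0,d_0)$, with the topology of uniform convergence on compact sets, is lcsc and acts properly. Let $\tau$ denote the action homomorphism of $\Gamma$, and let $H$ be the closure of $\tau(\Gamma)$. The $H$-orbits are closed and dense, so $M_0=H/L$, where $L$ is the compact stabilizer of $o$. The Radon measure $p_*\nu|_{M_0}$ is invariant under $\tau(\Gamma)$, and hence under $H$. It is therefore the image of a left Haar measure $m_H$ on $H$.

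\subsection{Discreteness}
Suppose that there are distinct elements $\gamma_n\in\Gamma$ with $\gamma_n\to e$ in $G$ and $\tau(\gamma_n)\to e$ in $H$. The set $B:=p^{-1}B(o,r)$ has finite positive measure, so there is $x\in X$ for which $B_x$ is non-empty and meets every compact set in a finite set. Fix $g\in B_x$. Then $p(\gamma_ngx)=\tau(\gamma_n)p(gx)$ lies in $B(o,r)$ for all large $n$. So the distinct points $\gamma_ng$ belong to $B_x$ and converge to $g$, a contradiction. Thus the graph of $\tau$ is discrete in $G\times H$.

\subsection{Finite covolume}
The set $Y_1$ is the disjoint union of the sets $\delta Y_0$, where $\delta$ runs over $\Delta/\Gamma$. A fundamental domain for $\Gamma$ in $G\times Y_0$ is therefore a fundamental domain for $\Delta$ in $G\times Y_1$, and $[Y_0]_\Gamma$ has mass $c(Y_1)$.

Consider the $\Gamma$-space
\[
\widetilde Y:=\{(y,h)\in Y_0\times H: ho=p(y)\}.
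\]
Its fibers over $Y_0$ are left cosets of $L$. Integrating their $L$-invariant probability measures against $\nu$, we get a $\Gamma$-invariant measure on $\widetilde Y$, which projects to $\nu$ on $Y_0$ and to $m_H$ on $H$. Hence $[Y_0]_\Gamma$, $[\widetilde Y]_\Gamma$ and $[H]_\Gamma=\Gamma\backslash(G\times H)$ all have the same finite mass. So the graph of $\tau$ is a lattice.

\subsection{The two model sets}
Let $\eps$ be as in Proposition \ref{prop:factor}(iii). The elements of $H$ which move each point of $B(o,r)$ by at most $\eps$ in the metric $d_0$ form a compact identity neighborhood $W_0$, and $\Sigma_0:=\tau^{-1}(W_0)$ is contained in $R_Z^2$.

If $\delta\in\Delta$ and $\delta B(o,r)$ meets $B(o,r)$, then $\delta\in\Gamma$ and $d_0(\delta o,o)<2r$. So we may take $\Sigma_1:=\tau^{-1}(W_1)$, where $W_1:=\{h\in H:d_0(ho,o)\le2r\}$. \qed

\section{Proof of Proposition \ref{prop:window}}

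Since $D\subset\Delta$, we have $c(Y)=1$, and so $Y_1$ is conull in $Y$. Let $S\subset M$ be the support of $p_*(\nu|_Z)$, and put $\eps:=r/10$. We shall bound the size of a $4\eps$-separated set $\{\xi_1,\dots,\xi_q\}\subset S$.

Let $A_0:=Z\cap p^{-1}B(o,\eps)$ and $A_i:=Z\cap p^{-1}B(\xi_i,\eps)$ for $1\le i\le q$. All these sets have positive measure. If $\nu(A_i\cap\delta A_0)>0$, then $\delta\in R_Z\subset D$ and $d(\delta o,\xi_i)<2\eps$. For a given $\delta$, this happens for at most one $i\ge1$. Hence
\[
\sum_{i=1}^q\frac{\nu(A_i\cap\delta A_0)}{\nu(A_i)}\le1_D(\delta)\qquad\text{for all }\delta\in\Delta.
\]
Multiply by $w_f(\delta)$, where $f\in\cP_0$, and sum over $\delta$. Since $Z_xZ_x^{-1}\subset\Delta$ almost surely, \eqref{eq:pairs} and \eqref{eq:density} give
\[
\sum_{i=1}^q\frac1{\nu(A_i)}\int_X\Big(\sum_{a\in(A_i)_x}f(a)\Big)\Big(\sum_{b\in(A_0)_x}f(b)\Big)\,d\mu(x)\le K_D.
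\]
Letting $f$ run through the sequence of Lemma \ref{lem:mean}, we obtain $q\,\nu(A_0)\le K_D$.

It follows that $S$ is covered by finitely many balls of radius $4\eps$. The orbit of $o$ is dense, so each of these balls lies in $\delta B(o,r)$ for some $\delta\in\Delta$. \qed

\section{Proof of Proposition \ref{prop:folner}}

Write $R:=R_Z$ and $\Gamma:=\langle R\rangle$, and let $\pi$ be the representation of $\Gamma$ on $L^2(Y,\nu)$. The vectors $v:=1_Z$ and $v':=1_{RZ}$ belong to this space. Let $\cS$ be the closure of $\pi(\Gamma)$ in the weak operator topology. It is a compact semigroup of positivity preserving contractions, and it is closed under adjoints.

\subsection{A gap}
Let $T\in\cS$ satisfy $\langle Tv,v\rangle>0$. If $\pi(g)$ is close enough to $T$, then $\langle\pi(g)v,v\rangle>0$, that is, $g\in R$. So $T$ lies in the closure of $\pi(R)$, and consequently
\begin{equation}\label{eq:gap}
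\langle T1_A,v'\rangle=\nu(A)\qquad\text{for every measurable }A\subset Z.
\end{equation}
This condition is weakly closed, and it implies that $Tv\neq0$.

Call an orthogonal projection $Q\in\cS$ \emph{visible} if $Qv\ne0$. The identity is visible. Every visible projection satisfies \eqref{eq:gap}, so the limit of a decreasing chain of visible projections is visible. By Zorn's lemma there is a minimal visible projection $E$. Let $\mathcal H$ be its range.

\begin{lemma}\label{lem:isometry}
If $T\in E\cS E$ and $Tv\neq0$, then $T$ is isometric on $\mathcal H$.
\end{lemma}

\begin{proof}
The powers $(T^*T)^n$ converge strongly to the orthogonal projection $Q\in\cS$ onto $\{\xi:\|T\xi\|=\|\xi\|\}$, and $Q\le E$. Since $\langle T^*Tv,v\rangle>0$, the spectral theorem gives $\langle(T^*T)^nv,v\rangle>0$ for every $n$. So all these powers satisfy \eqref{eq:gap}, and hence so does $Q$. Thus $Q$ is visible, and $Q=E$ by minimality.
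\end{proof}

\subsection{The minimal projection is central}
If $A\subset Z$ has positive measure, then $E1_A\neq0$ by \eqref{eq:gap}, and so
\[
\langle Ev,1_A\rangle\ge\langle E1_A,1_A\rangle>0.
\]
Hence the non-negative function $Ev$ is positive almost everywhere on $Z$. Therefore
\begin{equation}\label{eq:positive}
\langle E\pi(g)Ev,v\rangle=\langle\pi(g)Ev,Ev\rangle>0\qquad\text{for all }g\in R.
\end{equation}
By Lemma \ref{lem:isometry}, $E\pi(g)E$ is isometric on $\mathcal H$, which forces $\pi(g)\mathcal H\subset\mathcal H$. As $R$ is symmetric and generates $\Gamma$, the projection $E$ commutes with $\pi(\Gamma)$, and hence with $\cS$.

\subsection{The model}
Let $H$ be the set of those elements of the compact semigroup $E\cS$ which restrict to orthogonal operators on $\mathcal H$. The weak and strong operator topologies agree on $H$, so it is a topological group with identity $E$. The homomorphism $\tau(g):=E\pi(g)$ takes values in $H$, and its image is dense in $E\cS$. Put
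\[
U:=\{T\in E\cS:\langle Tv,v\rangle>0\}.
\]
This set contains $E$, is open in $E\cS$, and is closed under adjoints. If $T$ lies in its closure, then $T$ and $T^*$ both satisfy \eqref{eq:gap}, and Lemma \ref{lem:isometry} shows that $T\in H$. Thus $H$ is locally compact, and $U$ is a relatively compact open identity neighborhood in $H$. By \eqref{eq:positive}, $R\subset\tau^{-1}(U)$.

Finally, let $F\subset\tau^{-1}(U)$ be finite. Then $\langle\pi(a)Ev,v\rangle>0$ for every $a\in F$. These inequalities persist when $E$ is replaced by a sufficiently close $\pi(g)$, and then $Fg\subset R$. Taking $F=\{e,a\}$, we get $a=(ag)g^{-1}\in R^2$ for every $a\in\tau^{-1}(U)$. \qed

\end{document}
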